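# Long unknotting tunnels are geodesic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adams asked whether every unknotting tunnel of a one-cusped hyperbolic 3-manifold is isotopic to a geodesic. Cooper, Futer and Purcell proved this for generic Dehn fillings of a fixed two-cusped manifold. We prove it for every tunnel of length at least 8, in every one-cusped manifold. We also prove a uniform version of their Dehn filling theorem, with at most 60 exceptional lines of slopes.

## 1. Introduction

Hyperbolic manifolds are orientable and of finite volume. For topological statements we truncate their cusps.

An *unknotting tunnel* of $M$ is a properly embedded arc $\tau$ whose exterior is a genus two handlebody. Let $W(\tau)$ be a regular neighbourhood of $\partial M\cup\tau$. This compression body has a unique core arc up to isotopy, so it determines $\tau$.

Suppose $M$ has one cusp. The *length* $\operatorname{len}(\tau)$ is the distance between the lifts of the maximal cusp at the two ends of a lift of $\tau$.

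If $\sigma$ is a tunnel of a two-cusped manifold $X$, each filling $M=X(\mu)$ of one cusp has an *associated tunnel* $\tau$. It is defined by letting $W(\tau)$ be a regular neighbourhood of the union of $\partial M$, $\sigma$ and the filling solid torus. A *longitude* of $\mu$ is a slope meeting $\mu$ once.

### Previous results

Adams [A2] proved that tunnels of two-cusped manifolds are isotopic to geodesics, and asked about one-cusped manifolds. The answer is positive for two-bridge knots [AR, ASWY]. Tunnels can be arbitrarily long [CLP]. Related work treats short geodesic arcs [AK], compression bodies [LP] and tunnel systems [BuP]. The general statement is still listed as a conjecture in [E].

The strongest general result I know is the following.

> **Theorem (Cooper–Futer–Purcell [CFP, Theorem 1.3]).** Fix a two-cusped hyperbolic manifold $X$ with a tunnel $\sigma$. If $\mu$ and its shortest longitude $\lambda$ are sufficiently long, then the associated tunnel of $X(\mu)$ is isotopic to a geodesic.

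Both thresholds depend on $X$ and are not explicit. The tunnels in this theorem have length $2\ln\operatorname{length}(\lambda)+O(1)$ [CFP, Theorem 1.4].

### New results

**Theorem 1.** *Let $\tau$ be an unknotting tunnel of a one-cusped hyperbolic manifold $M$. If $\operatorname{len}(\tau)\ge 8$, then $\tau$ is isotopic to a geodesic.*

*Moreover, $M$ contains a simple closed geodesic $\gamma^*$ of length at most $4.01\,e^{-\operatorname{len}(\tau)/2}$ such that $\tau$ is associated to a tunnel of $M\smallsetminus\gamma^*$.*

Thus the Dehn filling hypothesis of [CFP] becomes a conclusion, and genericity is replaced by one universal inequality.

**Theorem 2.** *There is a universal constant $K$ with the following property. Let $X$ be any two-cusped hyperbolic manifold with a tunnel $\sigma$, and let $\mu$ be a slope on a cusp $T$. Suppose that $\mu$ has normalized length at least $K$, and that every longitude of $\mu$ has length at least $10$ on the maximal cusp at $T$. Then the associated tunnel of $X(\mu)$ is isotopic to a geodesic.*

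*The excluded slopes lie in the union of at most $60$ lines in Dehn surgery space and a finite set of universally bounded size.*

Here normalized length means length divided by the square root of the area of the cusp torus.

Both theorems follow from a criterion inside $M$. Let $\gamma^*$ be a simple closed geodesic with complex length $L=\ell+i\theta$, where $|\theta|\le\pi$, and maximal embedded tube radius $r$. Put
$$S=\sinh\tfrac L2,\qquad \eta=\min_{n\ge1}\left|\sinh\tfrac{nL}2\right|,\qquad R=\frac{|S|}{\eta},\qquad \omega=|S|e^{r}.$$

**Theorem 3.** *Let $\tau$ be a tunnel of a one-cusped hyperbolic manifold $M$, associated to a tunnel of $M\smallsetminus\gamma^*$. If $\eta\le0.074$ and $\omega\ge9.9$, then $\tau$ is isotopic to a geodesic, and*
$$2\ln R\le\operatorname{len}(\tau)\le2\ln R+2.78.$$

I do not settle Adams' question for tunnels shorter than 8, and I do not compute $K$.

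There are two main new steps. Proposition 6 replaces the $X$-dependent collar of [CFP] by a universal one. Proposition 7 is a ping-pong argument in a branched cover, which identifies a short geodesic with a core curve of $W(\tau)$ up to isotopy.

### Results used

Besides the inequalities of Shimizu and Jørgensen and standard 3-manifold topology, we use the following.

**(F1)** A tunnel of a two-cusped hyperbolic manifold is isotopic to a geodesic fixed pointwise by an orientation-preserving isometric involution [A2], [CFP, Lemma 2.9]. Each maximal cusp torus of such a manifold has a slope of length less than $4$ [CFP, Lemma 3.2]. Every maximal cusp torus has area at least $\sqrt3$ [A1].

**(F2)** The complement of a simple closed geodesic in a hyperbolic manifold is hyperbolic [Ko, Sa]. A smooth orientation-preserving involution of a hyperbolic manifold that has fixed points preserves some complete hyperbolic metric [BoP].

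**(F3)** (Filling theorem [HK, BB], as stated in [Ma, Theorem 1.2].) Given $J>1$, there is $K_0$, independent of $X$, with the following property. Suppose $\mu$ has normalized length at least $K_0$. Then $X(\mu)$ is hyperbolic and the core $\gamma^*$ is a geodesic. The filling identifies the complement of the $0.1$-thin cusp at $T$ with the complement of the $0.1$-thin tube about $\gamma^*$ by a $J$-bilipschitz diffeomorphism.

**(F4)** The metric completion of the universal cover of $M\smallsetminus\gamma^*$, with the metric induced from $M$, is CAT($-1$) [So, Lemma 1.2].

**(F5)** (Futer–Purcell [FP, Theorem 1.3], extending Breslin [Br].) Let $\Sigma$ be a Heegaard surface of a hyperbolic manifold, possibly with cusps. Suppose a closed geodesic has an embedded tube of radius $r$ with $2\pi(\cosh r-1)>2\pi|\chi(\Sigma)|$. Then the geodesic is isotopic into $\Sigma$.

The published proof of (F5) takes as given the minimax theorem announced by Pitts and Rubinstein, which was later proved for closed manifolds in [KLS]. The same input underlies [CFP, Theorem 2.3]. We use (F5) once, in the proof of Theorem 1. Theorems 2 and 3 do not depend on it.

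## 2. Groups generated by a cusp group and one element

Write $\mathbb H^3=\{(z,y):z\in\mathbb C,\ y>0\}$ and $M=\mathbb H^3/\Gamma$. Let the cusp group $\Lambda$ fix $\infty$. Suppose that $\Gamma=\langle\Lambda,\gamma\rangle$. This holds when $(\infty,\gamma\infty)$ represents a tunnel, since $\pi_1W(\tau)=\Lambda*\mathbb Z$ surjects onto $\Gamma$.

After conjugating by an affine map,
$$\gamma=\begin{pmatrix}C&S^2\\1&C\end{pmatrix},\qquad \gamma^n=\begin{pmatrix}C_n&S^2c_n\\c_n&C_n\end{pmatrix},\qquad C_n^2-S^2c_n^2=1. \tag{1}$$
The rotation $\iota(z)=-z$ inverts $\gamma$ and every element of $\Lambda$, so it normalizes $\Gamma$.

Put $R=\max_{n\neq0}1/|c_n|$. If $\gamma$ is parabolic, then $|c_n|=|n|$ and $R=1$. If $\gamma$ is loxodromic with complex length $L=\ell+i\theta$, then up to signs
$$C=\cosh(L/2),\qquad S=\sinh(L/2),\qquad c_n=\sinh(nL/2)/S.$$
In this case $R=|S|/\eta$ as above, and $|C|,|S|\le\cosh(\ell/2)$. The axis $A$ of $\gamma$ has endpoints $\pm S$. A point at distance $\rho$ from $A$ is moved by $\gamma$ a distance $\delta$ with
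$$\sinh^2(\delta/2)=\sinh^2(\ell/2)+|S|^2\sinh^2\rho. \tag{2}$$

Let $w$ be the length of a shortest translation in $\Lambda$. By Shimizu's lemma, every $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma\smallsetminus\Lambda$ has $|c|\ge1/w$. The maximal horoball at $\infty$ has height $h=\max_{g\notin\Lambda}1/|c|$. So if $(\infty,\gamma\infty)$ represents $\tau$, then
$$\operatorname{len}(\tau)=2\ln h,\qquad R\le h\le w. \tag{3}$$

The next lemma is a one-cusped analogue of the length bound in [A2].

**Lemma 4.**

(a) *If $w>2$, some element of $\Lambda\gamma$ has trace of modulus at most $2$.*

(b) *$w\le2R+2\sqrt{R^2+|S|^2}$.*

*Proof.* (a) The closed isometric discs of $\gamma^{\pm1}$ have radius 1 and centres $\mp C$. The traces in $\Lambda\gamma$ are $2C+t$, where $t$ runs over the translation vectors of $\Lambda$. If (a) fails, all $\Lambda$-translates of the two discs are therefore pairwise disjoint.

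Let $U\subset\mathbb C$ be the nonempty open complement of these translates. An element maps the exterior of its isometric disc into the isometric disc of its inverse. By induction on reduced words, every element of $\Gamma\smallsetminus\Lambda$ maps $U$ off itself. This is impossible, because $\Gamma$ has finite covolume and so has dense orbits on the sphere.

(b) The isometric disc of $\gamma^n$ has radius at most $R$. By (1), its centre $-C_n/c_n$ has modulus at most $\sqrt{R^2+|S|^2}$. So all these discs lie in the disc of radius $R+\sqrt{R^2+|S|^2}$ about $0$. If (b) fails, the $\Lambda$-translates of that disc are disjoint, and the same argument applies. ∎

For loxodromic $\gamma$, let $2r$ be the least distance between distinct $\Gamma$-translates of $A$. The next lemma does not assume that $\gamma$ is primitive.

**Lemma 5.** *Suppose $\gamma$ is loxodromic and $\eta\le0.074$. Then:*

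(a) *$\cosh(\ell/2)\le1.003$ and $w\le4.006R$.*

(b) *$2\eta\sinh r\ge0.9778$.*

(c) *Every $g\in\Gamma$ satisfies $|a^2-S^2c^2|\ge1/4.006$ and $|d^2-S^2c^2|\ge1/4.006$. The semicircle $gA$ has Euclidean radius at most $4.006|S|$.*

*Proof.* (a) We have $\sinh(\ell/2)\le\eta$. Lemma 4(b) reads $w\le2R(1+\sqrt{1+\eta^2})$.

(b) Choose $n$ realizing $\eta$. If $gA\ne A$, let $\Delta$ be the complex distance between these lines. Jørgensen's inequality for $\gamma^n$ and $g$ gives
$$4\eta^2\left(1+|\sinh(\Delta/2)|^2\right)\ge1.$$
Since $|\sinh(\Delta/2)|\le\cosh(\operatorname{Re}\Delta/2)$, we obtain $4\eta^2\sinh^2r\ge1-8\eta^2\ge0.9778^2$.

(c) For the same $n$, the lower left entry of $g^{-1}\gamma^ng$ is $c_n(a^2-S^2c^2)$. This element is loxodromic, so it is not in $\Lambda$. Shimizu's lemma gives $|a^2-S^2c^2|\ge R/w$. Replacing $g$ by $g^{-1}$ gives the second inequality. Finally, $gA$ has radius $|S|/|d^2-S^2c^2|$. ∎

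## 3. A universal collar

In this section $\gamma$ generates the stabilizer of $A$, $\eta\le0.074$ and $\omega\ge9.9$.

Rescale the coordinates by $1/\omega$, and put
$$s=S/\omega,\qquad k=\cosh(\ell/2),\qquad \varepsilon=k/\omega.$$
Then $|s|=e^{-r}$, and the highest point of $A$ is $o=(0,|s|)$. Lemma 5 gives
$$|s|^2\le0.0058,\qquad \varepsilon\le0.1014,\qquad \omega\ge0.9778R.$$

In the new coordinates, every $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$ satisfies
$$c=0\quad\text{or}\quad|c|\ge0.244, \tag{4}$$
$$|a|^2,\ |d|^2\ \ge\ 0.2496-0.0058|c|^2, \tag{5}$$
$$|b|^2\ge1-0.0058(|a|^2+|d|^2)-0.0058^2|c|^2\qquad\text{if } g\notin\langle\gamma\rangle. \tag{6}$$
Indeed, (4) is Shimizu's lemma, since $\omega/w\ge0.9778/4.006$. Inequality (5) follows from Lemma 5(c). For (6), use $\operatorname{dist}(o,go)\ge2r$ to get
$$|a|^2+|d|^2+|b/s|^2+|sc|^2=2\cosh\operatorname{dist}(o,go)\ge|s|^{-2}.$$

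Define
$$D=\{(z,y):\ |z|\le\varepsilon,\quad |z|\le ky,\quad |z|^2+y^2\ge|s|^2\}.$$
Each of the three conditions defines a hyperbolically convex set, so $D$ is convex. It contains the vertical ray above each of its points.

**Proposition 6.** *If $g\in\Gamma\smallsetminus\langle\gamma\rangle$, then $D\cap gD=\emptyset$.*

The last step of the proof tests discreteness on words in two rotations, in the spirit of Gehring and Martin [GM].

*Proof.* Suppose that $x=gx'$, with $x=(z,y)$ and $x'=(z',y')$ in $D$. Replacing $g$ by $g^{-1}$ if necessary, assume $y\ge y'$. If $c=0$, then $g$ is a translation with $|b|\le2\varepsilon$, contradicting (6). So $c\ne0$.

**Step 1: heights.** Put $u=|s|e^{\operatorname{dist}(x,A)}$ and $u'=|s|e^{\operatorname{dist}(x',A)}$. We have $\operatorname{dist}(x',A)=\operatorname{dist}(x,gA)$. The line $gA$ is at distance at least $2r$ from $A$ and has height at most $4.006|s|$. Hence
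$$uu'\ge1,\qquad y\le4.006\,u'. \tag{7}$$
Also $u\le2|s|\cosh\operatorname{dist}(x,o)=(|z|^2+y^2+|s|^2)/y$. By the definition of $D$,
$$u\le\min\{y+0.0161/y,\ 4.02y\}, \tag{8}$$
and the same holds for $u'$ and $y'$.

The right side of (8) is at most $0.495$ for $y\le0.46$. To see this, use the second term on $(0,0.1]$ and convexity of the first on $[0.1,0.46]$. So $y'\le0.46$ would give $u'\le0.495$, then $y\le1.983$, then $u\le1.992$. This contradicts $uu'\ge1$.

Thus $y\ge y'>0.46$, and (8) gives $u\le1.077y$ and $u'\le1.077y'$. By (7), $y\ge1/1.077$, which improves the first bound to $u\le1.02y$. Using (7) again,
$$\frac1{yy'}\le1.1,\qquad 1\le\frac y{y'}\le4.32.$$
Consequently
$$\frac1y+\frac1{y'}\le\sqrt{1.1}\left(\sqrt{4.32}+\frac1{\sqrt{4.32}}\right)<2.69.$$

Let $V$ be the line $(0,\infty)$. The point $x$ is within $\varepsilon/y$ of $V$ and within $\varepsilon/y'$ of $gV$. So $\delta=\operatorname{dist}(V,gV)\le0.273$. Put $Z=ad+bc$. The complex distance formula gives, for some real $\varphi$,
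$$Z=\cosh(\delta+i\varphi),\qquad \sinh^2\delta\le0.0765,\qquad |Z|\le1.04. \tag{9}$$

**Step 2: matrix entries.** The height formulas for $g$ and $g^{-1}$ read
$$y'/y=|cz'+d|^2+|c|^2y'^2,\qquad y/y'=|cz-a|^2+|c|^2y^2.$$
They give $|c|^2\le1.1$, $|d|\le1.11$ and $|a|\le2.19$. The first also gives $2|c||cz'+d|\le1/y$, so $|2cd|\le1.31$.

Now (5) and (6) give $|a|^2,|d|^2\ge0.243$ and $|b|\ge0.982$. Since $Z+1=2ad$ and $Z-1=2bc$, these bounds and (4) yield
$$|Z\pm1|\ge0.479. \tag{10}$$

**Step 3: two more elements.** Since $\iota$ normalizes $\Gamma$, the following elements lie in $\Gamma$:
$$g_2=g\iota g^{-1}\iota=\begin{pmatrix}Z&2ab\\2cd&Z\end{pmatrix},\qquad g_3=g_2g=\begin{pmatrix}a(2Z-1)&b(2Z+1)\\c(2Z+1)&d(2Z-1)\end{pmatrix}.$$
Applying (5) to $g_2$ gives $|Z|^2\ge0.239$. Since $|Z|^2=\sinh^2\delta+\cos^2\varphi$, it follows that $\sin^2\varphi\le0.8375$. Thus
$$(\operatorname{Im}Z)^2=\sinh^2\delta\,\sin^2\varphi\le0.0641.$$

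Let $Z_+=\pm Z$ have nonnegative real part. The last bound, together with $|Z|^2\ge0.239$, (9) and (10), gives $0.418\le\operatorname{Re}Z_+\le0.594$. Hence
$$|2Z_+-1|^2\le0.292,\quad |Z_++1|\le1.62,\quad |Z_+-1|\le0.64,\quad |2Z_++1|^2\le5.05.$$
In particular,
$$\tfrac12|Z_++1|\,|2Z_+-1|^2<0.237. \tag{11}$$
Write $a_3,b_3,c_3,d_3$ for the entries of $g_3$.

*Suppose $Z=Z_+$.* Then (11) says $|a_3d_3|<0.237$. On the other hand $|bc|\le0.32$, so $|c|\le0.33$ and $|c_3|<1$. By (5), $|a_3d_3|\ge0.243$. This is a contradiction.

*Suppose $Z=-Z_+$.* Then (11) says $|b_3c_3|<0.237$. We have $2Z+1\ne0$, since otherwise $g_2$ would be elliptic. So $c_3\ne0$, and
$$|b_3/c_3|=|b/c|>0.9>|s|^2.$$
By (1), this shows $g_3\notin\langle\gamma\rangle$.

Now $|ad|\le0.32$, so $|a|^2,|d|^2\le0.32^2/0.243$. This gives $|a_3|^2+|d_3|^2\le4.3$. Also $|c_3|<1$. By (6) and (4), $|b_3c_3|\ge0.987\cdot0.244>0.24$. This is again a contradiction. ∎

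## 4. Proof of Theorem 3

Let $X=M\smallsetminus\gamma^*$, and let $\sigma$ be the given tunnel of $X$. Lift $\sigma$ to an arc in the universal cover of $M$, running from $\infty$ to a lift $A$ of $\gamma^*$. Let $\gamma$ generate the stabilizer of $A$. Then $\Gamma=\langle\Lambda,\gamma\rangle$, and $(\infty,\gamma\infty)$ represents $\tau$.

The length estimate follows from (3) and Lemma 5(a). For the isotopy we use the coordinates of Section 3.

**Step 1: $\sigma$ is isotopic in $X$ to the image of the vertical ray above $o$.**

The rotation $\iota$ descends to an involution of $M$ that reverses $\gamma^*$. By (F2), $X$ has an $\iota$-invariant complete hyperbolic metric. By (F1), we may isotope $\sigma$ so that it is fixed pointwise by an isometric involution $\psi$ of this metric.

The map $\psi$ is a rotation by $\pi$ about $\sigma$, so it inverts the peripheral subgroups at both ends of $\sigma$. Hence $\psi$ and $\iota$ induce the same outer automorphism of the quotient $\Gamma$ of $\pi_1X$. Both act by $-1$ on the homology of the torus around $\gamma^*$.

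The finite order isometry $\psi\iota$ therefore acts on that torus by a translation. It extends to a periodic orientation-preserving diffeomorphism $f$ of the filled manifold, and $f$ induces the trivial outer automorphism of $\Gamma$.

A classical argument of Borel shows that $f$ is the identity. Otherwise some power of $f$ has prime order, and this power has a lift to $\mathbb R^3$ commuting with $\Gamma$. The lift has the same order, since $\Gamma$ has trivial centre. By Smith theory its fixed set is a line. Then $\Gamma$ acts freely and properly on a line, which is absurd.

So $\psi=\iota$. In the metric of $M$, the fixed set of $\iota$ is geodesic and meets $\gamma^*$ orthogonally. Thus $\sigma$ lifts to the perpendicular from $\infty$ to $A$, as claimed.

**Step 2: the isotopy.** We move the tunnel across triangles as in [CFP, §4], using Proposition 6 to keep it embedded.

Let $\zeta:\mathbb H^3\to A\cong\mathbb R$ be nearest point projection, with $\zeta(o)=0$ and $\zeta(\gamma x)=\zeta(x)+\ell$. Its fibres are planes, so along any geodesic it is constant or strictly monotone. Let $o'\in A$ be the point with $\zeta(o')=\ell/2$.

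The rotation $\gamma\iota$ exchanges $\infty$ and $\gamma\infty$. Its axis meets $A$ orthogonally at $o'$, and meets $(\infty,\gamma\infty)$ at $m=(C/\omega,1/\omega)$. Both points lie in $D$:

- For $m$, use $|C|\le k$ and $|C|^2+1\ge|S|^2$.
- At $o'$ we have $|z|^2+y^2=|s|^2\le\varepsilon^2$ and $|z|/y=\sinh(\ell/2)$.

For $q\in[o',m]$, let $\beta_q$ be the union of the rays from $q$ to $\infty$ and to $\gamma\infty$. Since $D$ is convex and $\iota$-invariant, $\beta_q\subset D\cup\gamma D$. Proposition 6 shows that $\beta_q$ misses its translates by $\Gamma\smallsetminus\langle\gamma\rangle$. Also $\zeta$ maps $\beta_q$ injectively into $(0,\ell)$, so $\beta_q$ misses its other nontrivial translates.

Thus the arcs $\beta_q$ project to an isotopy of embedded arcs in $M$. It runs from $\beta_{o'}$ to the geodesic $\beta_m=(\infty,\gamma\infty)$.

It remains to identify $\beta_{o'}$ with $\tau$. The triangle with vertices $\infty,o',\iota o'$ lies in $D$. On it $|\zeta|\le\ell/2$, with equality only at the two finite vertices. So its projection $Q\subset M$ is embedded, except that these two vertices are identified. Its base projects to $\gamma^*$, its altitude to $\sigma$, and its other two sides to $\beta_{o'}$.

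Hence $\partial M\cup Q$ collapses both onto $\partial M\cup\sigma\cup\gamma^*$ and onto $\partial M\cup\beta_{o'}$. These two complexes therefore have isotopic regular neighbourhoods. By uniqueness of the core arc, $\tau$ is isotopic to $\beta_{o'}$, and so to the geodesic $\beta_m$. ∎

## 5. Proof of Theorem 2

Apply (F3) with $J=1.001$, and let $r_0$ be the radius of the $0.1$-thin tube about $\gamma^*$.

The boundary of the $0.1$-thin cusp at $T$ has systole $2\sinh(0.05)>0.1$, so its area is bounded below universally. The meridian of the tube has length $2\pi\sinh r_0$. Therefore $r_0\to\infty$ as $K\to\infty$, uniformly in $X$.

Some power of $\gamma$ moves points on the boundary of the tube by $0.1$. Formula (2) for that power gives $\eta\sinh r_0\le\sinh(0.05)$. So $\eta\le0.074$ for large $K$.

Let $x$ be the distance from the thin cusp at $T$ to the boundary of the maximal cusp at $T$. By (F1), $x\le\ln40$. A shortest arc between distinct lifts of the thin tube avoids the interiors of all its lifts. It pulls back to an essential arc in $X$ from the thin cusp to itself, which has length at least $2x$. Thus
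$$r\ge r_0+x/J.$$

On the boundary of the thin tube, the helix with holonomy $L$ is a longitude of length at most $|L|\cosh r_0$. The hypothesis on longitudes gives $|L|\cosh r_0\ge10e^{-x}/J$. Hence, for large $K$,
$$\tfrac12|L|e^r\ \ge\ \frac{10\,e^{-x(1-1/J)}}{J(1+e^{-2r_0})}\ \ge\ 9.95.$$

If $|L|\le0.3$, then $|S|\ge0.996|L|/2$, and so $\omega\ge9.9$. If $|L|>0.3$, then $|S|\ge|L|/\pi>0.09$, and so $\omega\ge0.09e^{r_0}\ge9.9$ for large $K$. All conditions on $K$ are independent of $X$, and Theorem 3 applies.

We count the exceptions by Agol's method [Ag]. Two slopes of length less than 10 have intersection number less than $100/\sqrt3<59$. So these slopes inject into $\mathbb P^1(\mathbb F_{59})$, and there are at most 60 of them. The slopes having a given longitude form a line. In the same way, slopes of normalized length less than $K$ have pairwise intersection numbers less than $K^2$, so their number is universally bounded. ∎

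## 6. Proof of Theorem 1

### 6.1 Finding the short geodesic

Let $\operatorname{len}(\tau)\ge8$, and use the unscaled coordinates of Section 2. By (3), $w\ge e^4>54.59$.

By Lemma 4(a), we may choose the element $\gamma$ representing $\tau$ so that $|C|\le1$. Then $|S|^2\le2$, and Lemma 4(b) gives $R>13.6$. So $\gamma$ is loxodromic, and $\eta$ is realized by some $n\ge2$. Thus
$$\sinh\ell\le\eta=|S|/R\le\cosh(\ell/2)/R.$$
It follows that $\ell\le2\sinh(\ell/2)\le1/R$, that $|S|\le1.001$, and that $\eta\le0.074$. Lemma 5 now gives
$$\ell\le4.006\,e^{-\operatorname{len}(\tau)/2},\qquad |S|\sinh r>6.6. \tag{12}$$
In particular, $A$ projects to a simple closed geodesic $\gamma^*$ of length at most $\ell$.

So far this is only homotopy information, and $\gamma$ might be a proper power. We must show that $\gamma^*$ is isotopic to a core curve of $W(\tau)$.

### 6.2 Ping-pong in the branched cover

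Let $G=\pi_1(M\smallsetminus\gamma^*)$. It acts on the CAT($-1$) space $Y$ of (F4). The natural map $p:Y\to\mathbb H^3$ is 1-Lipschitz and equivariant with respect to $G\to\Gamma$. It is a covering away from the *branch lines*, which map isometrically onto translates of $A$.

The horoball $B=\{y>w\}$ misses $\Gamma A$ by Lemma 5(c). Choose a lift $\hat B\subset Y$, and identify its stabilizer in $G$ with $\Lambda$.

**Proposition 7.** *Let $\hat\gamma\in G$ be any element mapping to $\gamma$. Map $\Lambda*\langle v\rangle$ to $G$ by $v\mapsto\hat\gamma$. Then every element not conjugate into $\Lambda$ or $\langle v\rangle$ acts on $Y$ with stable translation length at least $1$.*

*Proof.* We begin with two comparison facts.

*Broken geodesics.* Suppose a broken geodesic $x_0,x_1,\dots$ in $Y$ has segments of length at least 2 and angles at least $2\pi/3$. We claim that
$$\operatorname{dist}(x_0,x_j)\ge j. \tag{13}$$
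Assume inductively that $\angle_{x_j}(x_0,x_{j+1})\ge\pi/2$. Comparison with $\mathbb H^2$ gives
$$\cosh\operatorname{dist}(x_0,x_{j+1})\ge\cosh2\cdot\cosh\operatorname{dist}(x_0,x_j).$$
It also gives $\angle_{x_{j+1}}(x_0,x_j)\le\arcsin(1/\cosh2)<\pi/6$, which continues the induction. Since $\cosh2>e$, this proves (13).

*Horospheres.* Let $\xi\in\partial Y$ be the centre of $\hat B$. Let $F$ be the exponential of the Busemann function at $\xi$, normalized to equal $1/(y\circ p)$ on $\hat B$. Since $p$ is 1-Lipschitz, $F\ge1/(y\circ p)$ everywhere. The connected set $\{F<1/w\}$ therefore equals $\hat B$.

Suppose that $F(x)=F(x')$ and $\delta=\operatorname{dist}(x,x')>0$. Comparison with a hyperbolic triangle having one ideal vertex gives
$$\cos\angle_x(x',\xi)\ge\tanh(\delta/2). \tag{14}$$
It also shows that moving both points a distance $\rho$ towards $\xi$ multiplies $\sinh(\delta/2)$ by at most $e^{-\rho}$. On $\partial\hat B$, a nontrivial element of $\Lambda$ has displacement $\delta$ with $2\sinh(\delta/2)\ge1$. Hence
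$$2\sinh\left(\tfrac12\operatorname{dist}(x,tx)\right)\ge wF(x)\qquad\text{if } F(x)\ge1/w\text{ and }1\ne t\in\Lambda. \tag{15}$$

Call two points *far apart* if their distance $\delta$ satisfies $\sinh(\delta/2)\ge3$. Then $\delta>2$ and $\tanh(\delta/2)>0.94$. Let $N$ be the open $r$-neighbourhood of $A$.

**Case 1: $\hat\gamma$ preserves no component of $p^{-1}(N)$.**

Then $x$ and $\hat\gamma x$ are far apart for every $x\in Y$. If $p(x)\notin N$, this follows from (2) and (12). Otherwise the segment $[x,\hat\gamma x]$ contains a point $x_1$ with $p(x_1)\notin N$, and the triangle inequality gives $\operatorname{dist}(x_1,\hat\gamma x_1)\le\operatorname{dist}(x,\hat\gamma x)$.

For $1\ne t\in\Lambda$, we have $|\operatorname{tr}(t\gamma^{-1})|\ge w-2>52$. Projecting to $\mathbb H^3$ shows that $x$ and $t\hat\gamma^{-1}x$ are also far apart.

The points $\xi$ and $\hat\gamma\xi$ are distinct, because $\gamma\infty\ne\infty$. On the line joining them choose $q$ with $F(q)=F(\hat\gamma^{-1}q)$. The lower left entry of $\gamma$ is 1, so the heights of $p(q)$ and $\gamma^{-1}p(q)$ have product at most 1. Hence $F(q)\ge1$.

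The points $tq$ and $t\hat\gamma^{-1}q$, for $t\in\Lambda$, lie on one horosphere about $\xi$. By (15) and the preceding paragraphs, they are pairwise far apart.

Take the Bass–Serre tree of $\Lambda*\langle v\rangle$, viewed as an HNN extension of $\Lambda$ over the trivial group. Equivariantly, send its vertices to translates of $\xi$, its edges to translates of $(\xi,\hat\gamma\xi)$, and its edge midpoints to translates of $q$.

An element as in the statement has an axis in this tree. Join the images of consecutive midpoints along the axis. Consecutive points are far apart. At each of them, by (14), the two segments make angles less than $\pi/6$ with opposite directions along a geodesic. So the angle between the segments is at least $2\pi/3$, and (13) gives the result.

**Case 2: $\hat\gamma$ preserves a component $\hat N$ of $p^{-1}(N)$.**

Linking number with $A$ shows that $\pi_1(N\smallsetminus A)$ injects into $\pi_1(\mathbb H^3\smallsetminus\Gamma A)$. So $\hat N$ is the universal branched cover of $N$, with a branch line $\hat A$.

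On $\hat A$ the function $F$ is proper and at least $1/|S|$. Let $\hat\sigma$ be the ray to $\xi$ from a minimum point of $F|_{\hat A}$. Since $\ln F$ is 1-Lipschitz, this ray realizes the distance from each of its points to $\hat A$.

Choose $q\in\hat\sigma$ at distance $\rho$ from $\hat A$, where $|S|\sinh\rho=3$. Then $\rho<r$ and $\tanh\rho>0.94$. Also
$$F(q)\ge\frac1{|S|e^\rho}>\frac1{6.2}.$$
By (15), the points of $\Lambda q$ are pairwise far apart. By (14), each segment $[q,tq]$ with $t\neq1$ makes an angle less than $\pi/6$ with the direction to $\xi$.

Use cylindrical coordinates on $\hat N$, with the angle taking values in $\mathbb R$. Consider two points at radius $\rho$ whose axial and angular coordinates differ by $\alpha$ and $\beta$. The segment between them lies in a convex hyperbolic wedge if $|\beta|<\pi$. Otherwise it lies in two half-plane strips joined along $\hat A$. So its length $\delta$ satisfies
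$$\cosh\delta=\cosh^2\rho\,\cosh\alpha-\sinh^2\rho\,\cos\left(\min\{|\beta|,\pi\}\right).$$
The element $\hat\gamma$ translates both coordinates, so $\operatorname{dist}(q,\hat\gamma^nq)\ge\operatorname{dist}(q,\hat\gamma q)$ for $n\ne0$. By (2), $q$ and $\hat\gamma^nq$ are far apart.

Along such a segment, parametrized by $t\in[0,\delta]$, we have as in $\mathbb H^3$
$$\sinh\operatorname{dist}(\,\cdot\,,\hat A)\le\sinh\rho\ \frac{\sinh(\delta-t)+\sinh t}{\sinh\delta}.$$
(In the hyperboloid model the left side is the norm of a linear map.) Differentiate at $t=0$. The angle $\phi$ between $[q,\hat\gamma^nq]$ and the direction to $\hat A$ then satisfies
$$\cos\phi\ge\tanh\rho\,\tanh(\delta/2)>0.94^2>\cos(\pi/6).$$

Now take the Bass–Serre tree of the free product $\Lambda*\langle v\rangle$. Send its two kinds of vertices to translates of $\xi$ and $\hat A$, its edges to translates of $\hat\sigma$, and its edge midpoints to translates of $q$. As in Case 1, the axis of an element gives a broken geodesic to which (13) applies. ∎

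### 6.3 The short geodesic is a core curve

Let $\Sigma$ be the genus two Heegaard surface bounding $W(\tau)$. By (12), $\cosh r>3$. By (F5), we may isotope $\tau$ and $\Sigma$ so that $\gamma^*\subset\Sigma$.

Shrink $W(\tau)$ slightly to a compression body $W$ disjoint from $\gamma^*$. Let $\kappa\subset\partial W$ be the nearby parallel copy of $\gamma^*$. Write $\pi_1W=\Lambda*\langle v\rangle$, where $v$ maps to $\gamma$ in $\Gamma$. The inclusion $W\subset M\smallsetminus\gamma^*$ induces a homomorphism as in Proposition 7.

The curve $\kappa$ is a longitude of $\gamma^*$. Its image in $G$ therefore translates a branch line by the length of $\gamma^*$, which is less than 1. By Proposition 7, $\kappa$ is conjugate in $\pi_1W$ into $\Lambda$ or $\langle v\rangle$. It is loxodromic in $\Gamma$, so it is conjugate to $v^j$ for some $j\ne0$. Thus $\gamma^*$ has length $|j|\ell$. Its length is at most $\ell$, so $j=\pm1$ and $\gamma$ generates the stabilizer of $A$.

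A standard transversality argument now gives an essential disc in $W$ disjoint from $\kappa$. Choose a homotopy equivalence from $W$ to a torus and a circle joined by an edge, sending $\partial M$ into the torus and $\kappa$ into the circle. By surgeries in the interior of $W$, make the preimage of the midpoint of the edge incompressible [He, Lemma 6.5]. Its components are then simply connected, and they miss $\kappa\cup\partial M$. If none were an essential disc, each would cut off a ball. The image of $\pi_1W$ would then be conjugate into one factor, which is false.

If this disc were nonseparating, cutting along it would give $T^2\times I$, and $\kappa$ would be peripheral. So it separates $W$ into $T^2\times I$ and a solid torus. For the same reason, $\kappa$ lies on the solid torus. Since $\kappa$ is not a proper power in $\Gamma$, it is a longitude of that solid torus, and hence isotopic to its core.

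Thus $W$ is isotopic to a regular neighbourhood of $\partial M\cup\sigma\cup\gamma^*$, where $\sigma$ is an arc dual to the disc. The complement of this neighbourhood is a handlebody. So $\sigma$ is a tunnel of $M\smallsetminus\gamma^*$, and $\tau$ is associated to it.

Finally, $\eta\le0.074$, and (12) gives $\omega>13$ and the stated bound on the length of $\gamma^*$. By Theorem 3, $\tau$ is isotopic to a geodesic. ∎
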